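\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\begin{document}

\title{Convergent renormalization group for electrons near a Van Hove singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weakly coupled $t$--$t'$ Hubbard model is studied near its Van Hove
singularity with an expansion that is proved to converge down to
$T=\exp(-c|U|^{-1/7})$. Up to logarithms, only an interval of chemical
potentials of width $U^4$ is left out, and only when $T<U^4$. Outside this
interval the Fermi level is not pinned, the self-energy is at most marginal,
and all pairing, spin and charge susceptibilities are $O(\log^2T)$. The proof
uses no curvature or nesting assumption. It also covers every regular Fermi
surface in any dimension, including three.
\end{abstract}
\maketitle

A saddle point of the band near the Fermi energy has long been considered a
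possible source of anomalous metallic behavior and of pairing in two
dimensions. Gonz\'alez, Guinea and Vozmediano~\cite{GGV} summed the leading
logarithms. They argued that repulsion pins the Fermi level to the saddle over
a range of chemical potentials set by the Hartree shift, that the electrons are
marginal, and that $d$-wave pairing follows. Later approximate flows gave
pinning over several percent of doping at $U=4t$, through a flattening of the
band~\cite{IKK}, and a competition between pairing and magnetism~\cite{HS}.
These calculations do not bound the terms they omit.

Convergence at exponentially low temperature is known for special Fermi
surfaces. They include smooth convex curves~\cite{DR,BGM} and two cases in
which Van Hove points are joined by straight segments: the half filled square
lattice~\cite{AMR}, and the honeycomb lattice with a counterterm that fixes the
Fermi surface~\cite{RW}. For a singularity without nesting, which is the case
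of Ref.~\cite{GGV}, Feldman and Salmhofer~\cite{FS} controlled each order of a
formal series with a counterterm. The convergent bounds known to us in that
case require $|U|$ to be smaller than a power of $T$~\cite{PS}. In three
dimensions, the results we know treat a single scale, or omit the self-energy
insertions~\cite{DMR}.

In the following we sum the whole series, for a given bare band. The usual
$\ell^1$ norms of propagators, whose size depends on the shape of the Fermi
surface, are replaced by operator and $\ell^2$ norms, which depend only on the
density of states. Lohmann~\cite{Loh} obtained bounds with a similar aim for
some of the amplitudes of the tree expansion.

We consider, on a periodic lattice of even side $L\ge1/T$ in $d$ dimensions,
\begin{equation}
H=\sum_{k,s}(\epsilon_k-\mu)c^\dagger_{ks}c_{ks}
+U\sum_xn_{x\uparrow}n_{x\downarrow},
\end{equation}
with real, symmetric hopping of finite range and $U$ of either sign. The
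$t$--$t'$ model has $d=2$ and
$\epsilon_k=-2\cos k_1-2\cos k_2+4t'\cos k_1\cos k_2$, with $|t'|<1/2$. Its
saddles, $k_s=(\pi,0)$ and $(0,\pi)$, lie at the energy $\mu_s=-4t'$. We take
$T<1/4$, put $\delta_j=2^{-j}$, and let $J\simeq\log_2(1/T)$ be the largest
integer with $2\delta_J>\pi T$.

Let $n$ be the density and ${\cal G}(\omega,k)$ the exact Matsubara propagator,
equal to $(-i\omega+\epsilon_k-\mu)^{-1}$ at $U=0$. Let $O$ be any Hermitian
operator quadratic in $c,c^\dagger$, pair terms included, whose coefficients
are bounded by one and join sites at distance at most $R$. Its susceptibility
is $\chi_O=-L^{-d}\partial_z\langle O\rangle_{H+zO}|_{z=0}$. The positive
constants $c$, $C$ and $\mu_0$ below depend only on the band and on $R$, which
we take at least as large as the hopping range.

Our result for the $t$--$t'$ model is the following. {\it Let $|U|J^7\le c$ and
$\eta=U^2J^{13}$. There is an interval $W$ of length at most $C\eta^2$, empty
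if $T\ge C\eta^2$, with these properties. For $\mu,\mu'\notin W$ within $\mu_0$
of $\mu_s$, there is a real dressed band $E(k;\mu)$, with $E-\epsilon$
Lipschitz in $k$ with constant $C\eta$, such that for all $\omega$, $k$
and $O$}
\begin{gather}
|{\cal G}(\omega,k)^{-1}+i\omega-E(k;\mu)|\le C\eta|\omega| ,\label{ra}\\
|E(k;\mu')-E(k;\mu)+\mu'-\mu|\le C|U|J^7|\mu'-\mu| ,\label{rb}\\
|n(\mu')-n(\mu)|\le CJ^2|\mu'-\mu| ,\qquad \chi_O\le CJ^2 .\label{rc}
\end{gather}

We prove a second statement at the same time. {\it For any band in any
dimension, let $\mu$ range over a compact interval on whose level sets
$\nabla\epsilon\ne0$. Then the same result holds with $W$ empty and with
$J^7,J^{13},J^2$ replaced by $J^6,J^{11},J$.} The constants then also depend on
the interval.

We first define the renormalization group. Put $\psi_1=c_\uparrow$ and
$\psi_2=c^\dagger_\downarrow$. Up to a constant,
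$H=\psi^\dagger e\psi+U\sum_x(n_{x1}-n_{x1}n_{x2})$, with
$e={\rm diag}(\epsilon-\mu,\mu-\epsilon)$. We add a source
$\psi^\dagger h\psi$, where $h$ is a complex matrix of range at most $R$, not
necessarily translation invariant. For Hermitian $h$, thermal averages are
Grassmann integrals with covariance $D_0^{-1}$, where $D_0=-i\omega+e+h$, and
with the above interaction, which we call $V_0$ (Theorem~2 of
Ref.~\cite{Sal}).

Let $\xi$ be a smooth even cutoff, equal to one on $[-1,1]$ and zero outside
$[-2,2]$. Set $\xi_0=1$ and $\xi_j=\xi(\omega/\delta_j)$. For $0\le j\le J$
define
\begin{equation}
\begin{gathered}
G_j=(\xi_j-\xi_{j+1})D_j^{-1},\qquad D_{j+1}=D_j+\xi_{j+1}\sigma_j,\\
-\log\int dP_{G_j}(\zeta)\,e^{-V_j(\psi+\zeta)}
={\rm const}+\bar\psi\sigma_j\psi+V_{j+1}(\psi),
\end{gathered}\label{rg}
\end{equation}
where $dP_G$ is the Gaussian measure and $V_{j+1}$ collects the terms with four
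or more fields. Thus $\sigma_j$ is absorbed in the remaining covariance
$\xi_{j+1}D_{j+1}^{-1}$, as in Ref.~\cite{BGM}. Only the frequency is cut off.
For $j\ge1$, $G_j$ vanishes unless $\delta_j/2<|\omega|<2\delta_j$, and
$\xi_{J+1}$ vanishes at all Matsubara frequencies.

The interaction is invariant under $\psi_x\to e^{\phi(x)}\psi_x$,
$\bar\psi_x\to e^{-\phi(x)}\bar\psi_x$, for complex $\phi$. Therefore, whenever
both sides are defined,
\begin{equation}
G_j[h^\phi]=e^\phi G_j[h]e^{-\phi},\quad
\sigma_j[h^\phi]=e^\phi\sigma_j[h]e^{-\phi},\quad
h^\phi=e^\phi(e+h)e^{-\phi}-e .\label{gauge}
\end{equation}

We write $\|\cdot\|$ for the operator norm and measure kernels in imaginary
time by
\[
|A|_j=\int_{-1/2T}^{1/2T}d\tau\,(1+\delta_j|\tau|)\sup_h\|A(\tau)\| .
\]
The supremum runs over the ball of sources under discussion, and instantaneous
terms count as point masses. This norm is submultiplicative under convolution.

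Let $K_j=\int\sigma_j(\tau)d\tau$ over the same interval. At $h=0$, the
symmetries of $H$ give $K_j={\rm diag}(K_j(k),-K_j(k))$ with $K_j(k)$ real. The
running band is $E_j=\epsilon-\mu+\sum_{i<j}K_i(k)$, and $E=E_{J+1}$. The only
property of $E_j$ that we need is a bound $\rho\ge1$ on its density of states:
\begin{equation}
L^{-d}\,\#\{k:|E_j(k)|\le\delta\}\le\rho\,\delta
\quad\hbox{for all }\delta\ge\delta_j .\label{dos}
\end{equation}
We may assume $\rho\le2^J$, since (\ref{dos}) is trivial for that value.

The main estimate is as follows. {\it Let $\lambda=|U|\rho J^5$ and
$J\lambda\le c$. There is a constant $r>0$ such that, if (\ref{dos}) holds at
the scales $1,\dots,j$, then $\sigma_j$ is analytic in the ball
$\|h\|<r\delta_j$, and there}
\begin{equation}
|\sigma_j|_j\le C\lambda\delta_j ,\qquad
|\tilde\sigma_j|_j\le C\lambda^2\delta_j .\label{main}
\end{equation}
Here $\tilde\sigma_j$ is $\sigma_j$ without its Hartree term, the on-site and
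instantaneous contribution of a single bare vertex. We prove (\ref{main}) by
induction, and verify (\ref{dos}) afterwards.

The step $j=0$ is standard. Pedra and Salmhofer~\cite{PS} showed that the
covariance $g_0=(1-i\omega)^{-1}$ obeys
$|\det[\langle u_a,u'_b\rangle g_0(X_a,Y_b)]_{a,b\le s}|\le C^s$, for all unit
vectors $u_a,u'_b$ and space-time points $X_a,Y_b$, uniformly in $T$ and $L$.
Such bounds also hold for Gram covariances and are preserved by sums. For
$\|h\|<r$ we have $\|G_0(\omega)-g_0(\omega)\|\le C/(1+\omega^2)$, so this
difference has a bounded Gram constant and $G_0$ has a determinant bound.
Since $|\omega|\ge1/2$ on its support, conjugation by $e^\phi$ and integration
by parts in $\omega$ give
$|G_0(\tau;x,y)|\le Ce^{-c|x-y|}(1+|\tau|)^{-3}$.

The single-scale tree expansion~\cite{SW,PS} then gives (\ref{main}) for
$j=0$. It also dominates the $2p$-leg kernel of $V_1$, uniformly in $h$, by a
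translation invariant measure. With one leg fixed, and with the weight
$e^{c\,{\rm diam}_x}(1+{\rm diam}_\tau)$, this measure has mass at most
$(C|U|)^{p-1}$. The four-leg kernel differs from the bare one by a term of mass
$CU^2$.

Now let $j\ge1$, assume (\ref{main}) at the earlier scales, and put
$\gamma_j=(\rho J\delta_j)^{1/2}$. We claim that, in the larger ball
$\|h\|<2r\delta_j$,
\begin{equation}
\|G_j(\tau)\|\le\frac{w_j(\tau)}{\delta_j},\qquad
\|\hbox{any row or column of }G_j(\tau)\|_2
\le\gamma_j\frac{w_j(\tau)}{\delta_j},\label{line}
\end{equation}
where $w_j$ is independent of $h$ and
$\int(1+\delta_j|\tau|)w_j\,d\tau\le C$. We also claim that
\begin{equation}
G_j(X,Y)=\sum_\alpha f_X(\alpha)f'_Y(\alpha),\qquad
\|f_X\|_2,\ \|f'_X\|_2\le C\gamma_j ,\label{gram}
\end{equation}
where at each fixed time $f$ and $f'$, as matrices in $(x,\alpha)$, have
operator norm at most $C$.

To see this, let ${\bf E}_j={\rm diag}(E_j,-E_j)$ and
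$\hat\xi=\xi(\omega/2\delta_j)$. On the support of $G_j$ we have
$D_j=-i\omega+{\bf E}_j+Z$, with
\[
Z=\hat\xi\Big[h+\sum_{i<j}(K_i[h]-K_i[0])+\sum_{i<j-1}(\sigma_i-K_i[h])
+\xi_j\sigma_{j-1}-K_{j-1}[h]\Big].
\]
By the Schwarz lemma, each term of the first sum is $O(\lambda\delta_j)$. Each
term of the second has the kernel
$\int d\tau'\sigma_i(\tau')[\hat\xi(\tau-\tau')-\hat\xi(\tau)]$. The bracket
has $|\cdot|_j$ norm at most $C\delta_j|\tau'|$, so this term is bounded by
$C(\delta_j/\delta_i)|\sigma_i|_i\le C\lambda\delta_j$. The last two terms are
bounded directly. Hence $|Z|_j\le C(r+J\lambda)\delta_j$.

Let $g$ be $(-i\omega+{\bf E}_j)^{-1}$ times a smooth function of
$\omega/\delta_j$ that equals one on the support of $G_j$ and vanishes unless
$\delta_j/4<|\omega|<4\delta_j$. Integration by parts and Poisson summation
give
\[
|g(\tau,k)|\le C\delta_j(\delta_j+|E_j(k)|)^{-1}(1+\delta_j|\tau|)^{-3}.
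\]
By (\ref{dos}), the averages over $k$ of $(\delta_j+|E_j|)^{-2}$ and of
$(\delta_j+|E_j|)^{-1}$ are at most $C\rho/\delta_j$ and $C\rho J$,
respectively. So $g$ obeys (\ref{line}). So does
$G_j=(\xi_j-\xi_{j+1})\sum_{s\ge0}(-gZ)^sg$, because $|g|_j|Z|_j\le1/2$ and
every term begins and ends with $g$.

For (\ref{gram}), write $G_j(\omega)=a^{1/2}Ba^{1/2}$, with
$a=|-i\omega+{\bf E}_j|^{-1}$ and $\|B\|\le2$. Let $\alpha$ run over
frequencies and sites, and build $f$ from $a^{1/2}$ and $f'$ from $Ba^{1/2}$,
each with a factor $T^{1/2}$ and its phase in $\tau$. There are
$O(\delta_j/T)$ frequencies, $\|a\|\le2/\delta_j$, and $a(x,x)\le C\rho J$,
which gives both bounds. Once $r$ and $J\lambda$ are small, the constants in
(\ref{line}) and (\ref{gram}) do not depend on the one in (\ref{main}). That
constant therefore does not grow along the induction.

We next need two operator inequalities. For a covariance of the form
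(\ref{gram}), represent $\psi_X$ by $\sum f_X(\alpha)(a_\alpha+b^\dagger_\alpha)$
and $\bar\psi_Y$ by $\sum f'_Y(\alpha)(a^\dagger_\alpha-b_\alpha)$, with
canonical fermions $a_\alpha,b_\alpha$. These operators anticommute, and their
vacuum expectation is the Gaussian integral. The combinations
$(a_\alpha+b^\dagger_\alpha)/\sqrt2$ and $(a^\dagger_\alpha-b_\alpha)/\sqrt2$
are the creation operators of another set of canonical fermions, which we
denote collectively by $\theta_\alpha$. A Gaussian integral is thus bounded by
the operator norm of a polynomial in the $\theta_\alpha$ alone.

By a tensor we mean a family $F_{\alpha_1\dots\alpha_s}$ of such polynomials,
all of the same parity. Declaring each index to be a row or a column index
turns $F$ into a block matrix. Let $\tn{F}$ be the largest operator norm
obtained in this way. This norm is submultiplicative under products in which
shared indices are summed: take those indices as columns of the left factor and
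as rows of the right one.

The first inequality concerns chains. Let $X_1(y),\dots,X_s(y)$ be tensors
depending on a site $y$, with parities independent of $y$, and sum any index
shared by two of them. For a vector $u$ and numerical matrices $B_a$ and $f$,
put
\[
F_\alpha=\sum_{y_1,\dots,y_s}u(y_1)X_1(y_1)B_1(y_1,y_2)X_2(y_2)\cdots
X_s(y_s)f(y_s,\alpha),
\]
where $\alpha$ is a new index. Then
\begin{equation}
\tn{F}\le\|u\|_2\,\|f\|\prod_a\|B_a\|\prod_a\sup_y\tn{X_a(y)} .\label{chain}
\end{equation}
Indeed, if $\alpha$ is a column index, $F$ is a product of block matrices in
which each $X_a$ is diagonal in $y$. If $\alpha$ is a row index, we write the
factors in the reverse order. This transposes $u$, $B_a$ and $f$, and otherwise
changes at most the overall sign. Without $u$ and $f$, the same argument bounds
the chain as an operator on $\ell^2$. Related bounds for graphs of numerical
matrices are due to Mingo and Speicher~\cite{MS}.

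The second inequality supplies an open index when there is none. Let
$F=\sum F_{\alpha_1\dots\alpha_s}\theta_{\alpha_1}\cdots\theta_{\alpha_s}$,
with numerical coefficients and $s$ {\it odd}. For $I\subset\{1,\dots,s\}$,
let $F^I$ be the tensor obtained by deleting the $\theta$'s in the positions
$I$ and leaving their indices open. Then
\begin{equation}
\|F\|\le\sum_{I\ne\emptyset}\sqrt{|I|!}\;\tn{F^I} .\label{odd}
\end{equation}
To prove it, normal order $F^\dagger F$ by Wick's theorem. Because $s$ is odd,
the term without contractions is $-FF^\dagger\le0$, and it can be dropped.
Every other term is specified by two sets $I,I'$ of equal size and a bijection
$\pi$ between them. It equals
$\pm\sum_\alpha F^I_\alpha(F^{I'}_{\pi\alpha})^\dagger$, so its norm is at most
$\tn{F^I}\,\tn{F^{I'}}$. Hence
$\|F\|^2\le\sum_{l\ge1}l!\,(\sum_{|I|=l}\tn{F^I})^2$, which implies
(\ref{odd}). The use of the anticommutator of an odd operator is familiar from
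lower bounds on fermionic energies~\cite{odd}.

We now expand $\sigma_j$ in the vertices of $V_1$. The tree formula~\cite{BK,SW}
writes a truncated expectation as a sum over trees joining its arguments. Each
tree line is a covariance. The other contractions carry, in addition, the
entries of a positive semidefinite matrix with unit diagonal, which is averaged
with a probability measure. We iterate this formula through (\ref{rg}), in the
manner of Ref.~\cite{GN}.

A term of the result is a tree on $\nu$ vertices, with weight $1/\nu!$. The
vertex $v$ has $2p_v\ge4$ legs. Each leg is external, or belongs to a tree
line, or is {\it loose}. Lines and loose legs carry a scale in $\{1,\dots,j\}$,
and external legs are given the scale $j+1$. A cluster of scale $i\ge0$ is a
connected component of the lines of scale at most $i$. A leg at one of its
vertices is {\it soft} if its scale exceeds $i$. The expansion has two
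properties:
\begin{itemize}
\item The loose legs of scale $i$ are integrated with the covariance
$\langle u_v,u_{v'}\rangle G_i$. The $u_v$ are unit vectors, orthogonal for
different clusters of scale $i$, and we absorb them in $f,f'$.
\item Every cluster of scale $i<j$ has at least four soft legs, because
$V_{i+1}$ has no constant or quadratic part.
\end{itemize}
Let $q=\sum_v(p_v-1)$. There are $N\le4q$ legs in all, $\nu\le q$ vertices and
$2q$ loose legs. We root the tree at one external leg. Each vertex then has one
entering leg, and we call its other legs outgoing.

The factorial in (\ref{odd}) prevents us from applying it to a large tree, so
we cut the tree at a set $P$ of vertices, the {\it anchors}. If $N\le J$, $P$
is empty. Otherwise we proceed from the leaves to the root. A vertex becomes an
anchor when it and its remaining descendants have more than $J$ legs, and these
vertices are then set aside. The vertices with external legs are also made
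anchors. Thus $|P|\le3N/J$, and removing the anchors leaves connected
{\it blocks} with at most $J$ legs each. A loss of $2^{CJ}$ for each anchor,
that is, of any fixed power of $T$, costs only $C^q$ in total.

In every cluster of scale $i$ without anchors, we expand the integral over the
loose legs of scale $i$ by Wick's rule, and factor each contraction as in
(\ref{gram}). These legs are called {\it paired}. The other loose legs are
represented by the operators $\theta$. Suppose that a set of vertices has all
its legs but two joined among themselves, by lines or pairs. By frequency
conservation, the term vanishes if those two legs are not external and their
scales differ by more than one. We discard all such terms.

We then fix all times, the internal indices, the displacements of the legs of
each vertex from its entering leg, and the positions of the anchors.
Displacements act as unitary shifts and do not affect (\ref{line}) or
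(\ref{gram}). The ratio of a vertex kernel to its dominating measure is a
function of the position of the vertex, bounded by one, and it will be included
in the factors $X_a$.

Each outgoing leg defines a tensor, its {\it branch}, which depends on the
position of its vertex. The branch of a loose leg is its field or its vector in
(\ref{gram}), with norm at most $C\gamma$. The branch of a line to an anchor is
a matrix element of $G$, at most $\gamma w/\delta$. The branch of any other
line consists of that line and the part of the block beyond it, summed over
positions, together with its lines to anchors. In a branch of this last kind we
choose an {\it end}, by the first of the following rules that applies.
\begin{enumerate}
\item Among the paired legs whose partner is outside the branch, take one with
the smallest scale index.
\item Take a line to an anchor, or a leg opened by an earlier use of
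(\ref{odd}).
\item Otherwise the branch has no open index. It is odd in $\theta$, since all
vertices are even and one line enters it. Apply (\ref{odd}), and use rule 2 in
each term.
\end{enumerate}
We apply (\ref{chain}) along the path from the first line to the end. A line to
an anchor acts there as a matrix $f$ with one column. The outgoing legs at the
vertices of the path that do not continue it are called {\it starts}. Their
branches make up the $X_a$, and are estimated in turn in the same way.

To begin the recursion, all the outgoing legs of anchors, except the external
one, are taken as starts. If there are no anchors, we begin with the operator
form of (\ref{chain}) on the path between the two external legs. In either
case, each resulting term is bounded by
\begin{equation}
C^N\prod_{{\rm lines}\ \ell}\frac{w_\ell(\tau_\ell)}{\delta_\ell}
\prod_{{\rm starts}\ b}\gamma_b ,\label{term}
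\end{equation}
times the factorials from (\ref{odd}). A vertex that is not an anchor has
$2p_v-2$ starts, so there are at most $2q+|P|$ starts.

The power counting rests on the following fact. {\it Apart from at most $\nu$
exceptions, counted over all scales $i<j$, every cluster without anchors has at
least two soft starts.}

Let ${\cal C}$ be such a cluster, of scale $i$. One of its soft legs is the
entering leg, and the path through that leg uses at most one more. Each of the
others, of which there are at least two, is either a start or is used by a path
that starts with a line inside ${\cal C}$. If there is no path of the latter
kind, we are done. Otherwise choose one, with first line $\ell$, such that the
part ${\cal C}'$ of ${\cal C}$ beyond $\ell$ is minimal.

No pair of scale at most $i$ joins ${\cal C}'$ to the rest of ${\cal C}$. If
one did, rule 1 would have selected an end of scale at most $i$. The tree path
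from that end to its partner contains $\ell$ and lies in a cluster of scale
$i$. So the end would lie in ${\cal C}$, and the chosen path would use no soft
leg.

It follows that all the legs of ${\cal C}'$, except $\ell$ and the soft ones,
are joined among themselves. The number of its soft legs is therefore odd. By
minimality, all of them but one are starts. If there are three or more, we are
done. If there is only one, it is not external, since external legs belong to
anchors or to the initial path. Because the term was not discarded, $\ell$ then
has scale exactly $i$. Each line can produce such an exception at one scale
only, and this proves the claim.

Let $s({\cal C})$ be the number of soft starts of ${\cal C}$. The number of
lines of scale greater than $i$ is the number of clusters of scale $i$, minus
one. At most $|P|$ of these clusters contain anchors. Therefore
\begin{equation}
\prod_\ell\delta_\ell^{-1}\prod_b\delta_b^{1/2}
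=\prod_{i=0}^{j-1}\Big[\frac12\prod_{{\cal C}\ {\rm of\ scale}\ i}
2^{1-s({\cal C})/2}\Big]\le\delta_j\,2^{J|P|+\nu}\le C^q\delta_j .\label{power}
\end{equation}

We must still sum over the positions of the anchors. Consider a block that
hangs from an anchor leg at $x$. Let $y$ be the farthest from $x$ of the
anchors, at most $J$ in number, that hang from the block. Take
$\phi=\kappa\,{\rm dist}(\cdot,x)$, with $\kappa$ a small constant times
$\delta_J$. Conjugating the lines on the tree path from $x$ to $y$ by
$e^{\pm\phi}$, according to their orientation, extracts a factor
$e^{-\kappa\,{\rm dist}(x,y)}$. The displacements inside the vertices on this
path are absorbed by their exponential weights.

By (\ref{gauge}), the conjugated lines are $G_i[h^{\pm\phi}]$, and
$\|h^{\pm\phi}\|<2r\delta_j$. So (\ref{line}) and (\ref{term}) still hold. A
line joining two anchors is treated in the same way. The sum over positions now
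costs at most $(CJ/\kappa)^d\le2^{CJ}$ for each anchor. The majorant is
translation invariant, so it also bounds the operator norm of the two-leg
kernel.

We integrate over the times using (\ref{line}). The weight $1+\delta_j|\tau|$
is at most the product of the weights of the lines and vertices. Besides
(\ref{power}), the factors at order $q$ are then as follows.
\begin{itemize}
\item The vertices give $(C|U|)^q$. The choices of the $p_v$, of the tree and
of its legs, divided by $\nu!$, give $C^q$ by Cayley's formula.
\item The scales of the lines and loose legs give $J^{3q}$.
\item The starts give $(\rho J)^{q+|P|/2}\le(C\rho J)^q$.
\item A block has at most $J$ legs. So the pairings cost at most $J^{1/2}$ for
each paired leg, and the factorials in (\ref{odd}) at most $J^{1/2}$ for each
opened leg. No leg is opened twice, and the total is at most $J^q$.
\item The sums over $I$ have at most $C^q$ terms. A term is fixed by the set of
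opened legs and the set of lines where rule 3 was used, since each opened leg
was opened at the nearest such line above it.
\end{itemize}
The terms of order $q$ thus contribute at most $(C\lambda)^q\delta_j$ to
$|\sigma_j|_j$. The term $q=1$ is one four-leg vertex with a closed line. Its
bare part is the Hartree term, and the rest has an extra factor $|U|$. Summing
over $q$ gives (\ref{main}), and uniform convergence gives analyticity in $h$.

The constant in (\ref{rg}) and the kernels of $V_{j+1}$ are estimated by also
anchoring the root and every vertex with an external leg. This changes the
bound by a factor independent of $q$, so their series converge as well. After
the first step only finitely many Grassmann variables are involved, and the
convergent series therefore solve (\ref{rg}). This completes the induction.

We now verify (\ref{dos}). In (\ref{gauge}), take $h=0$ and $\phi=ik'\cdot x$,
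with $k'$ a lattice momentum. Then $\|h^\phi\|\le C|k'|$, and
$\tilde\sigma_j[h^\phi]$ is $\tilde\sigma_j[0]$ shifted by $k'$. The Hartree
term does not depend on momentum. We use the Schwarz lemma if $|k'|<c\delta_j$,
and (\ref{main}) directly otherwise, to get
$|K_j(k+k')-K_j(k)|\le C\lambda^2|k'|$. Hence, as long as the flow is defined,
\begin{equation}
E_j-\epsilon+\mu\ \hbox{ is $O(\lambda)$ and has Lipschitz constant }
\eta_1=CJ\lambda^2 .\label{lip}
\end{equation}
Extend this function to the whole Brillouin zone with the same Lipschitz
constant. Since $1/L\le\delta$, the left side of (\ref{dos}) is at most a
constant times the volume of $\{|E_j|\le C\delta\}$. Only small $\delta$ need
be considered.

If $\nabla\epsilon\ne0$ on the Fermi surface, this set is covered by a bounded
number of balls. In each of them $E_j$ is monotone along some fixed direction,
with slope at least $c$. The volume is $O(\delta)$, and (\ref{dos}) holds at
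every scale with $\rho=C$.

In the $t$--$t'$ model the set avoids the band extrema if $\mu_0$ is small, and
the same argument applies away from the saddles. Around a saddle, consider a
dyadic annulus of radius $s\ge C\max(\eta_1,\delta^{1/2})$. It is covered by a
bounded number of discs of radius proportional to $s$, in which the slope is at
least $cs$. Each annulus thus contributes $O(\delta)$, and there are $O(J)$ of
them.

The remaining disc has area $O(\delta+\eta_1^2)$, which is $O(\delta)$ if
$\delta\ge\eta_1^2$. If $\delta<\eta_1^2$, then
$|E_j-E_j(k_s)|\le C\eta_1^2$ on the disc. It does not contribute when
$|E_j(k_s)|\ge A\eta_1^2$, for a large constant $A$. The two saddles have equal
energies by symmetry. Therefore (\ref{dos}) holds with $\rho=CJ$ whenever
\begin{equation}
\delta_j\ge\eta_1^2\qquad\hbox{or}\qquad|E_j(k_s)|\ge A\eta_1^2 .\label{cond}
\end{equation}
The constant in $\rho$ depends only on the band. With this $\rho$, $J\lambda$
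is a constant times $|U|J^7$, and $\eta_1$ is a constant times $\eta$.

We can now follow the Fermi level. A change of $\mu$ is a source $h$, so
Cauchy's estimate and (\ref{main}) give, at $h=0$,
\begin{equation}
\|\partial_h\sigma_j(\omega)\|+\|\partial_\mu\sigma_j(\omega)\|
+|\partial_\mu K_j(k)|\le C\lambda .\label{der}
\end{equation}
If $\delta_J\ge\eta_1^2$, then (\ref{cond}) always holds and $W$ is empty.
Otherwise let $j_*$ be the first scale with $\delta_{j_*}<\eta_1^2$. The band
$E_{j_*}$ is defined for every $\mu$ in our range, and
$\partial_\mu E_{j_*}=-1+O(J\lambda)$. Hence
\[
W=\{\mu:|E_{j_*}(k_s)|<(A+1)\eta_1^2\}
\]
is an interval, of length between $\eta_1^2$ and $C\eta_1^2$. The later steps
move $E_j$ by at most $C\lambda\delta_{j_*}<\eta_1^2$ in total. For
$\mu\notin W$, (\ref{cond}) therefore persists down to the scale $J$.

Let $\Delta$ denote the difference between two values $\mu,\mu'\notin W$. Then
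\begin{equation}
\sum_j\big(\|\Delta\sigma_j(\omega)\|+|\Delta K_j(k)|\big)
\le CJ\lambda|\Delta\mu| .\label{diff}
\end{equation}
If $W$ does not lie between them, this follows by integrating (\ref{der}). If
it does, we integrate (\ref{der}) for $j<j_*$, and bound the other scales by
$C\lambda\eta_1^2\le C\lambda|\Delta\mu|$. This proves (\ref{rb}).

We turn to the propagator. Let $\|h\|<r\delta_J$. The estimates used for $Z$
give $\|D_j+i\omega-{\bf E}_j\|\le|\omega|/2$ on the support of $\xi_j$, so all
the intermediate Gaussian measures exist. Let $M_j$ be the quadratic kernel of
$-\log\int dP_{\xi_jD_j^{-1}}(\zeta)e^{-V_j(\psi+\zeta)}$, and put
$\Gamma_j=\xi_{j+1}D_j^{-1}$. Completing the square in (\ref{rg}) gives
\[
M_j=\sigma_j(1+\Gamma_j\sigma_j)^{-1}
+(1+\sigma_j\Gamma_j)^{-1}M_{j+1}(1+\Gamma_j\sigma_j)^{-1},\qquad M_{J+1}=0 .
\]
Given $\omega$, define $i$ by $\delta_{i+1}<|\omega|\le\delta_i$, with $i=0$ if
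$|\omega|>1/2$. No field of this frequency is integrated before step $i$, so
${\cal G}=D_i^{-1}-D_i^{-1}M_iD_i^{-1}$. Moreover
$D_i=D_0+\sum_{j<i}\sigma_j$, and $\Gamma_j(\omega)=0$ for $j>i$. Since
$\|D_i^{-1}\|\le C/\delta_i$ and
$\sum_{j\ge i}\|\sigma_j\|\le C\lambda\delta_i$, we can expand the inverses:
\begin{equation}
{\cal G}^{-1}=D_0+\sum_{j=0}^J\sigma_j+Q,\qquad
\|Q\|\le C\lambda^2\delta_i .\label{dyson}
\end{equation}
Here $Q$ is a geometrically convergent series of alternating products of
$D_i^{-1}$ and the $\sigma_j$ with $j\ge i$, at least quadratic in the latter.
Comparing two values of the parameters term by term, we obtain
\begin{equation}
\|\Delta{\cal G}^{-1}\|\le
C\Big(\|\Delta D_0\|+\sum_j\|\Delta\sigma_j\|\Big).\label{dG}
\end{equation}
The Hartree terms do not depend on frequency, so the time moment in
(\ref{main}) gives $\|\sigma_j(\omega)-K_j\|\le C\lambda^2|\omega|$. Inserted
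in (\ref{dyson}) at $h=0$, this proves (\ref{ra}).

Finally, we consider the pairing channel and the other instabilities. From
(\ref{ra}) and (\ref{dos}),
\begin{equation}
T\sum_\omega L^{-d}\sum_k|{\cal G}(\omega,k)|^2
\le CT\sum_\omega\min\Big(\frac\rho{|\omega|},\frac1{\omega^2}\Big)
\le C\rho J .\label{bubble}
\end{equation}
The bound on the density follows from
$\Delta{\cal G}=-{\cal G}(\mu')\,\Delta{\cal G}^{-1}{\cal G}(\mu)$, together
with (\ref{diff}), (\ref{dG}), (\ref{bubble}) and the Cauchy--Schwarz
inequality.

An operator $O$ that conserves $S_z$ has the form $\psi^\dagger o\psi$ plus a
constant, with $\|o\|\le C$. Taking $h=zo$,
\[
\chi_O=\Big|T\sum_\omega L^{-d}\,{\rm tr}\,
\big[o\,{\cal G}\,(\partial_z{\cal G}^{-1})\,{\cal G}\big]\Big|\le C\rho J ,
\]
by (\ref{der}), (\ref{dG}) and (\ref{bubble}). A general $O$ is the sum of a
spin scalar and three Cartesian components of spin vectors. Each of these
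conserves $S_z$ after a spin rotation, which leaves $H$ invariant. Since
$\chi_O$ is a nonnegative quadratic form in $O$, (\ref{rc}) follows. The same
steps with $\rho=C$ and $W$ empty prove the statement for regular Fermi
surfaces.

In summary, the three effects proposed in Ref.~\cite{GGV} have been bounded
nonperturbatively, uniformly in the volume, for $T\ge\exp(-c|U|^{-1/7})$. By
(\ref{rb}), the saddle moves relative to the Fermi level at the free rate, up
to a correction $O(|U|J^7)$. Any pinning is confined to $W$, which has width
$O(U^4J^{26})$ in chemical potential and $O(U^4J^{28})$ in density. When $T$ is
any fixed power of $|U|$, this is far smaller than the Hartree shift. By
(\ref{ra}), the dynamical self-energy is at most linear in the frequency, up to
logarithms. By (\ref{rc}), no pairing, magnetic or charge susceptibility
exceeds the order $\log^2T$ of the free Cooper bubble.

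The result does not describe the ground state, and it does not establish
pairing at lower temperatures. Inside $W$ and for $T<C\eta^2$, it leaves open a
flattening of the band within a distance $O(\eta)$ of the saddles. The powers
of $J$ are not optimized. Where Refs.~\cite{DR,BGM,AMR,RW} apply, they have
smaller powers and give finer information on the self-energy.

\end{document}
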